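# A proof of the Burris–Schelp conjecture on vertex-distinguishing edge colorings

Claude

*Autonomous unpublished manuscript*

**Abstract.** A proper edge coloring of a simple graph $G$ is *vertex-distinguishing* if no two vertices are incident with the same set of colors. Such colorings exist when $G$ has no isolated edge and at most one isolated vertex, and $\chi'_{vd}(G)$ denotes the least number of colors they need. Counting the vertices of each degree gives a lower bound $k(G)$, and Burris and Schelp conjectured in 1997 that $k(G)+1$ colors always suffice. The best general bounds so far were $\lfloor 5.5k(G)+6.5\rfloor$, due to Gao, Shan, Wang, and Zhou, and $2k(G)$ for connected graphs, due to He. We prove the conjecture in full.

## 1. Introduction

Graphs are finite and simple. Multigraphs may have parallel edges but no loops. An *edge-$k$-coloring* $\varphi$ gives each edge a color from $[1,k]=\{1,\dots,k\}$ so that adjacent edges get different colors. The *color-set* $\varphi(v)$ of a vertex $v$ consists of the colors on its edges. If all color-sets are distinct, then $\varphi$ is *vertex-distinguishing*, or a *$k$-vdec*. These colorings go back to Aigner, Triesch, and Tuza [1] and to Burris and Schelp [7].

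A graph admits such a coloring exactly when it has no isolated edge and at most one isolated vertex. We then call it a *vdec graph*, and write $\chi'_{vd}(G)$ for the least possible $k$. If $G$ has $n_d$ vertices of degree $d$, then a $k$-vdec requires $\binom kd\ge n_d$ for every $d$. Let $k(G)$ be the least $k$ satisfying these inequalities.

**Conjecture 1.1** (Burris and Schelp [7]). *Every vdec graph $G$ satisfies $\chi'_{vd}(G)\le k(G)+1$.*

Balister, Bollobás, and Schelp [2] confirmed the conjecture for unions of paths and for unions of cycles. Balister, Kostochka, Li, and Schelp [3] confirmed it when $\delta(G)\ge5$ and $\Delta(G)\ge\sqrt{2|V(G)|}+4$, and He [13] for connected regular bipartite graphs. Gao, Shan, and Wang [11] treated large dense regular graphs, and Czerwiński [9] proved an asymptotic version for regular graphs of fixed degree.

For arbitrary vdec graphs, Bazgan, Harkat-Benhamdine, Li, and Woźniak [4] obtained the bound $|V(G)|+1$, and Gao, Shan, Wang, and Zhou [12] obtained $\lfloor5.5k(G)+6.5\rfloor$. He [13] lowered the latter to $2k(G)$ for connected graphs, and to $2k(G)-\delta(G)+3$ when $\delta(G)\ge3$. We settle the conjecture.

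**Theorem 1.2.** *Every vdec graph $G$ satisfies $k(G)\le\chi'_{vd}(G)\le k(G)+1$.*

The upper bound is attained by $K_4$. Indeed $k(K_4)=4$, while in a $4$-vdec each color would be seen by exactly three vertices, which is impossible.

We distinguish the vertices one at a time, moving the unused color-sets by Kempe changes. A vertex can be handled as long as it has an untreated neighbor, so the main difficulty is the last vertex of each component.

The device of concatenating Kempe chains (Lemma 3.1) comes from the balancing argument in [3]. For vertices of degree two it is the cycle switching of Bryant, Horsley, and Maenhaut [6]. The shortening of paths in Lemma 3.3 is modeled on the arguments of Bryant and Horsley for cycle packings [5].

Section 2 deduces Theorem 1.2 from three lemmas, which are proved in Sections 3 and 4.

## 2. Proof of Theorem 1.2

We write $S+c$ for $S\cup\{c\}$ and $S-c$ for $S\setminus\{c\}$. A *leaf* is a vertex of degree one. An edge coloring is *vd on $U$* if the vertices of $U$ have distinct color-sets. We need the following extension of Vizing's theorem, and include its short proof.

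**Theorem 2.1** (Chetwynd and Hilton [8]). *Let $H$ be a multigraph in which some vertex $z$ is incident with all multiple edges. Then $H$ has an edge-$K$-coloring for every $K>\Delta(H)$.*

*Proof.* If $v$ is incident with no multiple edge, then Vizing's fan argument at $v$ (see [14, Chapter 2]) adds the edges at $v$, one by one, to an edge-$K$-coloring of $H-v$. So we may assume that the vertices other than $z$ are $1,\dots,m$ and are all adjacent to $z$. Let $m'\in\{m,m+1\}$ be odd. Working modulo $m'$, color each edge $ij$ with $i+j$, and for each $i$ color one edge $zi$ with $2i$. Give the remaining $d_H(z)-m$ edges distinct new colors. ∎

Call a graph *$K$-feasible* if it has no isolated vertex, has no isolated edge, and satisfies $n_d\le\binom{K-1}{d}$ for all $d$. Its maximum degree is then at most $K-1$, and at most one vertex has degree $K-1$. Every union of its components is also $K$-feasible.

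An edge whose ends have degrees $p$ and $q$, with $2\le p\le q\le K-2$, is *reducible* if
$$p=q,\qquad\text{or}\qquad q\le K-4,\qquad\text{or}\qquad (p,q)=(K-3,K-2).$$
In the next three lemmas, $G$ is $K$-feasible.

**Lemma 2.2.** *If $G$ has a bipartition in which no degree occurs in both parts, then $G$ has a $K$-vdec.*

**Lemma 2.3.** *Let $G$ be the disjoint union of $G'$ and $G''$. Suppose that $G'$ has a $K$-vdec and no leaf, and that each component of $G''$ has a leaf or a vertex of degree $K-1$. Then $G$ has a $K$-vdec.*

**Lemma 2.4.** *Let $D$ be a component of $G$ that has a reducible edge and no leaf. If $G-V(D)$ has a $K$-vdec, then so does $G$.*

*Proof of Theorem 1.2.* Put $K=k(G)+1$. An isolated vertex can be ignored, so we may assume that $G$ is $K$-feasible. Let $G''$ be the union of the components with a leaf or a vertex of degree $K-1$. Let $G_0$ be the union of those remaining components that have no reducible edge.

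Every edge of $G_0$ joins a vertex of degree at most $K-4$ to one of degree $K-3$ or $K-2$. Hence $G_0$ has a $K$-vdec by Lemma 2.2. Add the other components outside $G''$ one at a time by Lemma 2.4, and then add $G''$ by Lemma 2.3. ∎

## 3. Proofs of Lemmas 2.2 and 2.3

Let $H$ be a multigraph and $U\subseteq V(H)$. From now on, a *coloring* is an edge-$K$-coloring of $H$ that is vd on $U$, and $\varphi$ always denotes the current coloring. Vertices outside $U$ are *free*. A *hole* is a subset of $[1,K]$ that is not the color-set of any vertex in $U$.

For distinct colors $s,t$, let $S^{st}$ be the image of a set $S$ under the transposition of $s$ and $t$. We call $S$ *split* if $S^{st}\ne S$. The *$(s,t)$-ends* are:

- the free vertices whose color-sets are split;
- the holes $S$ for which $S^{st}$ is not a hole.

**Lemma 3.1.** *The $(s,t)$-ends can be partitioned into pairs with the following property. For each pair, there is a coloring in which its two ends (as holes or as color-sets) are replaced by their images under the transposition, while all other holes and the color-sets of all other free vertices are unchanged.*

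*Proof.* Take the edges colored $s$ or $t$, and add a *link* between distinct $u,u'\in U$ whenever $\varphi(u')=\varphi(u)^{st}$. The resulting multigraph has maximum degree at most two. Its vertices of degree one are the free vertices with split color-sets and the vertices $u\in U$ for which $\varphi(u)^{st}$ is a hole. These correspond bijectively to the ends, so the nontrivial path components pair up the ends.

Exchange $s$ and $t$ on one such path. An internal vertex either keeps its color-set or trades it with the vertex linked to it. An endvertex $u\in U$ moves into the hole $\varphi(u)^{st}$ and leaves the hole $\varphi(u)$. ∎

We call these paths *chains* and the two ends of a pair *mates*. To *switch* a pair, or either of its ends, is to perform the exchange above. The pairs are recomputed after every switch.

*Proof of Lemma 2.2.* By Theorem 2.1, $G$ has an edge-$K$-coloring. Let $U$ be a maximal set on which some edge-$K$-coloring is vd, and suppose that $y\notin U$. By feasibility there is a hole of size $d_G(y)$. Choose the coloring and such a hole $Z$ to minimize $|Z\setminus\varphi(y)|$.

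By the maximality of $U$ we have $Z\ne\varphi(y)$, so there are colors $s\in\varphi(y)\setminus Z$ and $t\in Z\setminus\varphi(y)$. The mate of the $(s,t)$-end $y$ must be $Z$, since otherwise switching $y$ would bring it closer to $Z$. Thus the chain from $y$ ends with an edge colored $s$, at a vertex of degree $d_G(y)$. This vertex lies in the same part $P$ as $y$.

Links do not change the part, and the colors alternate along the chain. So, starting from $y$, every edge leaving $P$ has color $s$ and every edge entering $P$ has color $t$. This is a contradiction. ∎

### Counting holes

Let $W\subseteq[1,K]$ be a *palette* of $n$ colors, and let $J\subseteq[1,K]\setminus W$. A *layer* with parameters $(n,d)$ is a family
$$\mathcal C=\mathcal C(J,W,d)=\{J\cup X: X\subseteq W,\ |X|=d\}.$$
We name its members by their parts $X$ in $W$. In particular, when $d=2$ its holes form a graph on $W$. A switch is *in $W$* if both of its colors belong to $W$. Such a switch preserves the number $h$ of holes in $\mathcal C$.

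For $t\in W$, let $f_t$ be the number of holes of $\mathcal C$ containing $t$, so that $\sum_t f_t=dh$. Alternatively, let every $f_t$ count the holes avoiding $t$, so that $\sum_t f_t=(n-d)h$.

Fix $s\in W$. For an $(s,t)$-pair $\pi$, let $\partial f(\pi)$ be the change in $f_s$ caused by switching $\pi$. An end in $\mathcal C$ contributes $\pm1$ to this change, and any other end contributes $0$. Split holes that are not ends occur in couples $S,S^{st}$. Hence, under either convention,
$$\sum_\pi\partial f(\pi)=f_t-f_s. \tag{1}$$

We shall declare certain ends, always outside the layers being counted, to be *protected*. A pair is *admissible* if it contains no protected end.

**Lemma 3.2.** *Suppose that, for each $t\in W-s$ and in every coloring reached by admissible switches, at most $m_t$ holes of $\mathcal C$ are mates of protected $(s,t)$-ends. Let $M\ge\sum_{t\ne s}m_t$.*

(a) *Admissible $(s,t)$-switches, with $t\in W-s$, lead to a coloring with $f_s\ge(\sum_t f_t-M)/n$.*

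(b) *Suppose further that there are always at most $m_t$ protected $(s,t)$-ends. Let $\mathcal D$ be a layer on $W$ disjoint from $\mathcal C$, and let $g_t$ count its holes containing $t$. If an integer $\theta$ satisfies $\theta\le g_s$ and $\theta\le\frac1n\sum_t g_t$, then the coloring in* (a) *can be chosen with $g_s\ge\theta$.*

*Proof.* (a) Maximize $f_s$. Then every admissible pair has $\partial f\le0$, so (1) gives $f_t-f_s\le m_t$. Sum over $t$.

(b) Subject to $g_s\ge\theta$, maximize first $f_s$ and then $g_s$. An admissible pair with $\partial f>0$ has $\partial g\ge-1$. So if $g_s>\theta$, there is no such pair and we conclude as in (a).

Suppose that $g_s=\theta$. An admissible pair with $\partial f+\partial g>0$ would have $\partial f\ge0$ and $\partial g\ge0$, contrary to our choice. Hence $(f_t-f_s)+(g_t-\theta)\le m_t$. Sum over $t$ and use $\sum_t g_t\ge n\theta$. ∎

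To *freeze* $s$ is to apply Lemma 3.2 to the holes containing $s$, and then pass to the layer $\mathcal C(J+s,W-s,d-1)$. This preserves $n-d$ and leaves $h'\ge(dh-M)/n$ holes. Since $d\binom{n-1}{d-1}=n\binom{n-2}{d-2}+\binom{n-2}{d-1}$,
$$h\ge\binom{n-1}{d-1}+\varepsilon\quad\Longrightarrow\quad \frac{dh-M}{n}\ge\binom{n-2}{d-2}+\frac{\binom{n-2}{d-1}+d\varepsilon-M}{n}. \tag{2}$$

### Distinguishing one more vertex

Let $x,y$ be distinct free vertices. A *supply* of $x$ on $W$ is a set $A$ of one of the following two kinds.

- **(S1)** $A=W\setminus\varphi(x)$.
- **(S2)** $A=\{c\in W:\varphi(x)+c\text{ is a hole}\}$, where we require $\varphi(x)\cap W=\emptyset$.

The same formula defines $A$ after switches in $W$. Let $s,t\in W$. If $A$ is not split, then no $(s,t)$-switch changes it. If $A$ is split, there is a single end (the vertex $x$, or a hole $\varphi(x)+c$) whose switch replaces $A$ by $A^{st}$, and all other pairs leave $A$ unchanged. We call this *the end $A$*.

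We say that $y$ *can be served from $A$* if switches in $W$ lead to a coloring in which $\varphi(y)+c$ is a hole for some $c\in A\setminus\varphi(y)$.

**Lemma 3.3.** *Suppose that $|\varphi(y)\cap W|=1$, and let $L$ be the graph of holes of $\mathcal C(\varphi(y)\setminus W,W,2)$. If $|A|\ge2$ and $|E(L)|\ge|W|-1$, then $y$ can be served from $A$.*

*Proof.* Consider all colorings reached by switches in $W$, and in each write $\varphi(y)\cap W=\{e\}$. Suppose that $e$ never has a neighbor in $A$. Note that an edge $cs$ of $L$, with $c\ne t$ and $ct\notin E(L)$, is an $(s,t)$-end whose switch turns it into $ct$.

Call a path in $L$ *good* if it has odd length and joins $e$ to $A$, or has positive even length and both endvertices in $A$. We claim that no good path ever occurs. Otherwise, let $v_0v_1\dots v_\ell$ be a shortest one over all our colorings. Then $\ell\ge2$.

Suppose that $\ell$ is even. We may assume $e\ne v_0$, and we have $e\ne v_1$. Switch the $(e,v_1)$-end $y$. The color at $y$ becomes $v_1$, and $v_0$ stays in $A$. So the edge $v_0v_1$ must have disappeared, and it was the mate of $y$. Now $v_1\dots v_\ell$ is a shorter good path.

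Suppose that $\ell$ is odd and $v_0=e$. Then $v_1\notin A$. Take $b\in A-v_\ell$ and switch the $(b,v_1)$-end $A$, so that $v_1,v_\ell\in A$ afterwards. Since $e$ has no neighbor in $A$, the mate was $y$ or the edge $v_0v_1$. Again $v_1\dots v_\ell$ is a shorter good path. This proves the claim.

Choose distinct $a,b\in A$, and call $e,a,b$ the three *terminals*, allowing $e\in\{a,b\}$. They cannot all lie in one component of $L$. Indeed, in a spanning tree of that component, either $a$ or $b$ is at odd distance from $e$, or $a$ and $b$ are at even distance from each other.

Choose the coloring and $a,b$ so that the number of components containing terminals is minimum and, subject to this, their total order is maximum. Since $L$ is disconnected and has at least $|W|-1$ edges, some component $Q$ contains a cycle $C$. For each of the at most two terminals in $Q$, fix a shortest path from it to $C$. Some vertex $s$ of $C$ lies on none of these paths.

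Let $cs$ be an edge of $C$, and let $t$ be a terminal in another component $Q'$. Switch the $(s,t)$-end $cs$, turning it into $ct$.

- If its mate is an edge at $s$, then $Q'$, the path $C-s$, and the terminals of $Q$ now lie in one component.
- Otherwise, all of $V(Q)\cup V(Q')$ now forms one component. If the mate is $y$ or $A$, the affected terminal moves between $s$ and $t$, and so stays in this component.

If $Q$ contained a terminal, the number of components containing terminals has decreased. If not, their total order has increased. Both outcomes contradict our choice. ∎

**Lemma 3.4.** *Let $|W|=n$ and $|\varphi(y)\cap W|=d-1$, where $d\ge2$ and $r=n-d\ge1$. Suppose that $\mathcal C(\varphi(y)\setminus W,W,d)$ has $h$ holes, that $|A|\ge2$, and that $A\not\subseteq\varphi(y)$. Then $y$ can be served from $A$ in each of the following cases:*

(i) $h\ge\binom{n-1}{d-1}$;

(ii) $r\ge3$ *and* $h+2>\frac2{r+1}\binom nd$;

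(iii) $d=3$ *and* $3h>n(r+1)$;

(iv) $d=3$, $|A|\ge3$, *and* $3h>n(r+1)-2$.

*Proof.* Take distinct $a,b\in A$ with $a\notin\varphi(y)$. Freeze, one after another, $d-2$ colors of $\varphi(y)\cap W$ other than $b$. When freezing $s$, protect $y$, and protect the $(s,t)$-end $A$ if $t\in\{a,b\}$. Then $a$ and $b$ stay in $A$. Since $y$ is an end for $r+1$ values of $t$, we may take $M=r+3$. The final palette has $r+2$ colors, so by Lemma 3.3 it suffices that more than $r$ holes remain.

In case (i), we have $M\le n$ at each step, so (2) shows that the inequality in (i) is preserved. At the end it reads $h\ge r+1$.

In case (ii), we have $M\le2r$, so $h'+2\ge\frac dn(h+2)$ and the inequality in (ii) is preserved. At the end it reads $h>r$.

In case (iii), the single step leaves at least $(3h-r-3)/n>r$ holes.

In case (iv), protect only $y$. Switches preserve $|A|$, so at least two colors of $A$ remain in the palette. At least $(3h-r-1)/n>r$ holes remain. ∎

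**Corollary 3.5.** *Let $\Delta(H)\le K-1$, and let $y$ be a free vertex of degree $d\ge2$, where $U$ has at most $\binom{K-1}d$ vertices of degree $d$. Suppose that $y$ has a neighbor $x$ such that either $x$ is free, or $x\in U$ is a leaf and $U$ has at most $K-1$ leaves. Then $H$ has an edge-$K$-coloring that is vd on $U+y$.*

*Proof.* Delete an edge $xy$, and in the second case remove $x$ from $U$. Take $W=[1,K]$, with the supply (S1) in the first case and (S2) in the second. The supply has at least two colors, including the former color of $xy$. There are at least $\binom{K-1}{d-1}$ holes of size $d$. Apply Lemma 3.4(i), and restore $xy$ with the color $c$ that it provides. ∎

*Proof of Lemma 2.3.* Identify all leaves of $G''$ into one vertex. This creates no loop, and the maximum degree is still at most $K-1$. By Theorem 2.1, $G''$ has an edge-$K$-coloring that is vd on its leaves. Combine it with a $K$-vdec of $G'$, and let $U$ consist of $V(G')$ and the leaves.

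In each component of $G''$, choose a root: a neighbor of a leaf if there is one, and the vertex of degree $K-1$ otherwise. Add the other non-leaves to $U$ in order of decreasing distance from the root. Corollary 3.5 applies because each of them has a free neighbor when its turn comes.

A root adjacent to a leaf is then added by the second case of Corollary 3.5. Any other root is the only vertex of its degree, so it is already distinguished. ∎

## 4. Proof of Lemma 2.4

Let $xy$ be a reducible edge of $D$, with $d_G(x)=p\le q=d_G(y)$, and put $r=K-q\ge2$.

Replace $xy$ by $r$ parallel edges. The maximum degree is still at most $K-1$, so Theorem 2.1 gives an edge-$K$-coloring of the modified component. Start with $U=V(G)\setminus V(D)$. Use Corollary 3.5 to add the vertices of $D$ other than $x,y$, in order of decreasing distance from $\{x,y\}$.

Now delete the parallel edges. Of the $r+1$ colors missing at $y$, at least $r$ are also missing at $x$. Hence
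$$|\varphi(x)\setminus\varphi(y)|\le1.$$

From now on, $H=G-xy$ and $U=V(G)\setminus\{x,y\}$, so $|\varphi(x)|=p-1$ and $|\varphi(y)|=q-1$. Suppose that $G$ has no $K$-vdec. Then, in every coloring,
$$\text{no color }c\notin\varphi(x)\cup\varphi(y)\text{ makes }\varphi(x)+c\text{ and }\varphi(y)+c\text{ distinct holes.}\tag{3}$$
In particular, $y$ cannot be served from a supply of kind (S2) on a palette that meets $\varphi(y)$.

### 4.1. Equal degrees

Assume that $p=q$.

**Claim 4.1.** *Some coloring satisfies $|\varphi(x)\setminus\varphi(y)|=1$.*

*Proof.* Suppose not, and consider the colorings with $\varphi(x)=\varphi(y)$. Call this common set $T$. Whenever $T$ is split, $x$ and $y$ are mates, since otherwise we could switch just one of them. So switching a hole never changes $T$.

Fix a neighbor $w$ of $y$ in $H$, and write $S=\varphi(w)$ and $s=\varphi(yw)$. Bars denote complements in $[1,K]$. If possible, choose the coloring so that $\overline T$ meets both $S$ and $\overline S$.

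Call two colors a *safe couple* if, in every coloring with these values of $T,S,s$, switching a hole in these two colors preserves $T,S,s$. Any two colors of $S-s$ are safe, as are any two colors of $\overline S$. So are $s$ and any $t\in\overline T$, because $w$ then lies on the chain joining $x$ and $y$. If $\overline T$ meets both $S$ and $\overline S$, the safe couples therefore form a connected graph on $[1,K]$.

Otherwise, take $t\in\overline T$ and a color $c\ne s$ such that exactly one of $c,t$ lies in $S$. This is possible because $2\le|S|<K$. If switching a hole in the colors $c,t$ changed $S$, then, as $|\overline T|\ge2$, the set $\overline T$ would meet both the new $S$ and its complement. By our choice this cannot happen. So $c,t$ are safe, and the safe couples again form a connected graph.

Consider the $|S|$-sets that are holes in some coloring with the given $T,S,s$. This family is nonempty by feasibility. It is invariant under the transpositions of safe couples, which generate the symmetric group. Hence it contains $S$, which is absurd since $w\in U$. ∎

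**Claim 4.2.** *Let $W$ be a palette of $N\ge4$ colors. Suppose that $\varphi(x)=J+s$ and $\varphi(y)=J+e$, where $J\cap W=\emptyset$ and $s,e\in W$ are distinct. Let $L$ be the graph of holes of $\mathcal C(J,W,2)$. Then $|E(L)|\le N$. If equality holds then, after possibly exchanging the names of $x$ and $y$, switches in $W$ that move neither $x$ nor $y$ lead to $d_L(s)=3$.*

*Proof.* Apply Lemma 3.3 on $W-s$, with the supply $N_L(s)$ of kind (S2). It shows that
$$\text{we never have both }d_L(s)\ge2\text{ and }|E(L-s)|\ge N-2. \tag{4}$$

Let $m=|E(L)|\ge N$. Protect $x$ and $y$, and maximize $d_L(s)$ by admissible switches. By (1), we have $d_L(e)\le d_L(s)+2$, and $d_L(t)\le d_L(s)+1$ for all other $t$. If $d_L(s)\le1$, then $2m\le1+3+2(N-2)=2N$, which forces $m=N$ and $d_L(e)=3$. Exchanging $x$ and $y$ in that case, we may assume $d_L(s)\ge2$.

By Lemma 3.2(a) with $M=N$, a sequence of admissible switches leads to $|E(L-s)|\ge((N-2)m-N)/N$. This bound equals $N-3$ if $m=N$, and exceeds $N-3$ if $m>N$. So the sequence reaches $d_L(s)\le\max\{3,m-N+2\}$.

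Each switch changes $d_L(s)$ by at most two, so $d_L(s)\ge2$ when this inequality first holds. By (4), we must have $m=N$ and $d_L(s)=3$. ∎

Take a coloring from Claim 4.1. The layer of all $q$-sets has at least $\binom{K-1}{q-1}+2$ holes. Freeze colors of $\varphi(x)\cap\varphi(y)$ one at a time, protecting $x$ and $y$, so that $M=2r+2$. By (2), the bound
$$h\ge\binom{n-1}{d-1}+2 \tag{5}$$
survives a step whenever $\binom{n-2}{d-1}+d>3r+2$.

If $r\ge3$ and $d\ge4$, this holds because $\binom{r+2}{3}+4>3r+2$. If $r=2$ and $d\ge5$, it holds because $2d>8$. We thus obtain a layer on a palette $W$ that satisfies (5) and falls under one of the following three cases.

**Case 1: $d=2$.** Here $n=r+2\ge4$ and $h\ge n+1$, contrary to Claim 4.2.

**Case 2: $d=3$ and $r\ge3$.** Here $n\ge6$. Write $\varphi(x)\cap W=\{i,s\}$ and $\varphi(y)\cap W=\{i,e\}$. The holes containing $i$ form a graph $L$ on $W-i$. Maximize $|E(L)|$ by switches in $W$ that move neither $x$ nor $y$. Lemma 3.2(a) and (5) give
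$$|E(L)|\ge\frac{3h-2(n-2)}n>n-2.$$
By Claim 4.2, $|E(L)|=n-1$, and we may assume $d_L(s)=3$. Since $x$ is not an $(i,s)$-end, maximality and (1) show that at most $|E(L)|+1=n$ holes of the layer contain $s$.

Let $h_1$ be the number of holes of the layer avoiding $s$, and let $f_t$ count those among them that contain $t$. Then $f_i=n-4$. For $t\in W\setminus\{i,s\}$, consider an $(i,t)$-pair avoiding $x$ and $y$. If it increased $f_i$, it would remove at most one edge of $L$ at $s$, contradicting (4).

Hence (1) gives $f_e\le f_i+1$, and $f_t\le f_i+2$ for the other $n-3$ colors $t$. Therefore
$$3h_1\le(n-1)(n-4)+2(n-3)+1=n^2-3n-1,$$
and so $3h\le n^2-1$. But (5) gives $3h\ge n^2-1+(n-4)(n-5)/2$, a contradiction.

**Case 3: $r=2$ and $n\in\{5,6\}$.** We pass to complements in $W$. Put $X=W\setminus\varphi(x)$ and $Y=W\setminus\varphi(y)$, which are triples. The complements of the non-holes of the layer form a graph $O$ on $W$, and (5) gives $|E(O)|\le n-3\le3$.

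An edge $cs$ of $O$, with $c\ne t$ and $ct\notin E(O)$, represents an $(s,t)$-end whose switch turns that edge into $ct$. Statement (3) becomes:
$$\text{if }X\ne Y\text{ and }c\in X\cap Y,\text{ then }X-c\text{ or }Y-c\text{ is an edge of }O. \tag{6}$$

**Claim 4.3.** *Suppose that $X=\{a,t_1,t_2\}$ and $Y=\{a,u_1,u_2\}$ meet only in $a$, that $t_1t_2\in E(O)$, and that $u_1u_2\notin E(O)$. Then $O$ has exactly two further edges. They are $at_1,at_2$, or they are $au_1,au_2$, or both have the form $t_iu_j$.*

*Proof.* Label $\{t,t'\}=\{t_1,t_2\}$ and $\{u,u'\}=\{u_1,u_2\}$ in any of the four ways. Suppose that none of $ut',tu',at',au'$ is an edge, and switch the $(t,u)$-end $tt'$. If its mate is $x$, then (6) fails for $c=u$. Otherwise it fails for $c=a$.

So for each labeling, one of these four pairs is an edge. Arrange the labelings in a $2\times2$ array indexed by $(t',u')$. An edge $at_i$ accounts for a row, an edge $au_j$ for a column, and an edge $t_iu_j$ for a diagonal. At most two such edges are available, and they cover the array only if there are two of the same kind. ∎

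Initially $|X\cap Y|=2$. Write $X=\{a,t,t'\}$ and $Y=\{a,t,u\}$, and put $F=X\cup Y$. Minimize the number of edges of $O$ inside $F$ by switches in $W$ that move neither $x$ nor $y$.

By (6), each of $a,t$ is adjacent to $t'$ or $u$. So at most $n-5$ edges are not inside $F$, and some $u'\in W\setminus F$ has no neighbor in $F$. For $v\in F$, each edge at $v$ inside $F$ is a $(v,u')$-end, and by minimality its mate is $x$ or $y$. Hence $t'$ and $u$ each have at most one neighbor in $F$. By the symmetry between $a$ and $t$, we may assume that $tt'$ and $au$ are edges.

The mate of the $(t,u')$-end $tt'$ is $x$: if it were $y$, the switch would violate (6) for $c=a$. Now switch the $(t,u')$-end $y$. Then $Y=\{a,u,u'\}$, the edges $tt'$ and $au$ remain, and $uu'$ is not an edge. By Claim 4.3,
$$E(O)=\{tt',au,au'\},$$
and in particular $n=6$.

The mate of the $(a,t)$-end $tt'$ is $y$, since otherwise switching it would violate (6). Switch the $(a,t)$-end $au$. This preserves $X$, $Y$, and $tt'$, so Claim 4.3 gives $E(O)=\{tt',tu,tu'\}$.

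Finally, let $z$ be the color in $W\setminus(X\cup Y)$. By (6) again, the mate of the $(t,z)$-end $tt'$ is $x$. Switching the $(t,z)$-end $tu$ therefore preserves $X$, $Y$, and $tt'$, and creates the edge $zu$. This contradicts Claim 4.3.

### 4.2. Distinct degrees

Assume that $j=q-p\ge1$. Since $xy$ is reducible, either $r\ge4$, or $r=2$ and $j=1$.

Choose $I\subseteq\varphi(x)\cap\varphi(y)$ with $|I|=p-2$. We freeze the colors of $I$ one at a time, simultaneously in the layer $\mathcal D$ of $p$-sets and the layer $\mathcal C$ of $q$-sets. We protect $x$ and $y$, so that $M=2r+j+2$. Each layer initially has at least $\binom{n-1}{d-1}+1$ holes, where $(n,d)$ are its own parameters. We show that both bounds can be preserved.

For $\mathcal D$ we have $d\ge3$ and $n-d=r+j$, so
$$\binom{n-2}{d-1}+d\ge\binom{r+j+1}{2}+3>M.$$
By Lemma 3.2(a) and (2), we can make at least $\theta=\binom{n-2}{d-2}+1$ holes of $\mathcal D$ contain the color being frozen. Also $\binom{n-2}{d-1}+d\ge n$, so (2) with $M=0$ shows that $\theta$ is at most the average in Lemma 3.2(b).

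We may therefore apply Lemma 3.2(b) to $\mathcal C$. For this layer $d\ge j+3$, so
$$\binom{n-2}{d-1}+d\ge\binom{r+2}3+j+3>M,$$
and (2) preserves its bound as well.

We arrive at the palette $W=[1,K]\setminus I$, of size $n=r+j+2$. Put $d=j+2$. The holes of $\mathcal D$ now form a graph $L$ on $W$, and $\mathcal C$ has $h$ holes, where
$$|E(L)|\ge n,\qquad h\ge\binom{n-1}{d-1}+1.$$

Henceforth we consider only colorings reached by switches in $W$. In each of them, write $\varphi(x)\cap W=\{s\}$ and $\varphi(y)\cap W=T$, so that $|T|=j+1$. The set $N_L(s)$ is a supply of $x$ of kind (S2) on $W-s$. Call a coloring *ready* if $d_L(s)\ge2$ and $N_L(s)\not\subseteq T$.

**Claim 4.4.** *Some coloring is ready.*

*Proof.* Apply Lemma 3.3 with the roles of $x$ and $y$ exchanged, and with the supply $W\setminus T$ of kind (S1). This gives a coloring in which $s$ has a neighbor $a\notin T$. Suppose that no coloring is ready, and consider any coloring with such a neighbor. Then $N_L(s)=\{a\}$.

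Let $t\in W\setminus\{s,a\}$. Every edge $tc$ with $c\ne a$ is an $(s,t)$-end. Its mate is $x$ or the edge $sa$, since otherwise switching it gives a ready coloring. If $ta$ is an edge, then $sa$ is not an end. Thus $d_L(t)\le2$. In the case of equality, $x$ is the mate of an edge at $t$, and so is $sa$ if it is an end.

Similarly, every edge $ac$ with $c\ne s$ is an $(s,a)$-end whose mate is $x$ or $y$. So $d_L(a)\le3$, with equality only if $s\in T$. Since the degrees of $L$ sum to at least $2n$, equality holds in all these bounds. In particular, $s\in T$.

Take $t\in W\setminus(T+a)$ and switch the $(s,t)$-end $y$. Its mate is neither $x$ nor $sa$. Afterwards $s$ still has the neighbor $a\notin T$, but $s\notin T$. This contradicts what we have just proved. ∎

**Case 1: $j\ge2$.** Here $r\ge4$. Choose a ready coloring, with $s\in T$ if possible, and distinct $a,b\in N_L(s)$ with $a\notin T$. Protect $x$, $y$, and the edges $sa,sb$. As $t$ runs over $W-s$, the three objects $x,sa,sb$ are $(s,t)$-ends at most $3(n-1)-2$ times in total.

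Suppose that $s\in T$. Then $y$ is an end $r+1$ times, so we can freeze $s$ in $\mathcal C$ with $M=4r+3j+2$. Since $\binom{r+j}{j+1}\ge\binom{r+j}2\ge3(r+j-1)$, we have
$$\binom{n-2}{d-1}+d+n\ge4r+5j+1>M.$$
By (2), at least $\binom{n-2}{d-2}$ holes remain. Lemma 3.4(i) on $W-s$ now contradicts (3).

Suppose that $s\notin T$, so that no ready coloring has $s\in T$. Then $y$ is an $(s,t)$-end exactly when $t\in T$. Its mate must be one of $x,sa,sb$, since otherwise switching $y$ gives a ready coloring with $s\in T$. We may therefore take
$$M=3(n-1)-2-(j+1)=2n+r-4.$$
By Lemma 3.2(a), we can make the number $h'$ of holes of $\mathcal C$ avoiding $s$ satisfy
$$h'\ge\frac{rh-M}n>\frac dn\binom{n-1}d-2.$$
As $d/n\ge4/(r+4)\ge2/r$, Lemma 3.4(ii) applies on $W-s$, with $r-1$ in place of $r$. This contradicts (3).

**Case 2: $j=1$.** Here $n=r+3$, $d=3$, and $h\ge\binom{r+2}2+1$. Put $g_t=d_L(t)$, so that $\sum_t g_t\ge2n$.

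Suppose first that some coloring has $s\in T$ and $g_s\ge2$. Protect $x$ and $y$, and freeze $s$ by Lemma 3.2(b), with $\theta=2$ and $M=2r+3$. By (2), at least
$$r+1+\frac{\binom{r+1}2-2r}{r+3}>r$$
holes remain. Lemma 3.3 on $W-s$ then contradicts (3). Thus
$$\text{no coloring has both }s\in T\text{ and }g_s\ge2. \tag{7}$$

Let $f_t$ count the holes of $\mathcal C$ avoiding $t$, so that $\sum_t f_t=rh$. Choose a ready coloring that maximizes first $f_s$ and then $g_s$. By (7), $s\notin T$. Parts (iii) and (iv) of Lemma 3.4, applied on $W-s$, give
$$3f_s\le r(r+2),\qquad\text{and}\qquad 3f_s\le r(r+2)-2\ \text{ if }g_s\ge3. \tag{8}$$
Put $\lambda=\frac{3(r+1)}{2(r+3)}$. Then $\lambda>1$ if $r\ge4$, and $\lambda=9/10$ if $r=2$.

*Subcase 2.1: $g_s=2$.* Let $t\in W-s$. An $(s,t)$-pair avoiding $x$ and $y$ has $\partial f+\partial g\le0$. Otherwise, switching it would remove no edge at $s$ and would give a better ready coloring.

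If $t\notin T$, then $y$ is not an end, and the pair containing $x$ has $\partial f+\partial g\le1$. If $t\in T$, then by (7) the mate of $y$ is $x$ or an edge of $L$ at $s$. In either event, the pairs containing $x$ or $y$ contribute at most $0$ in total.

By (1), $(f_t-f_s)+(g_t-2)$ is therefore at most $1$ for the $r$ colors $t\notin T+s$, and at most $0$ for $t\in T$. Summing gives $nf_s\ge r(h-1)$, and hence
$$3f_s\ge\lambda\, r(r+2).$$
This contradicts (8) if $r\ge4$. If $r=2$, it gives $f_s\ge3$, which also contradicts (8).

*Subcase 2.2: $g_s\ge3$.* By (7), $x$ and $y$ are $(s,t)$-mates for each $t\in T$. Fix $a\in N_L(s)\setminus T$. An $(s,t)$-pair avoiding $x$, $y$, and $sa$ has $\partial f\le0$. Otherwise, switching it would remove at most one edge at $s$ and would give a better ready coloring.

The mate of $x$ lies in $\mathcal C$ for at most $r$ values of $t$, and the mate of $sa$ for at most $r+1$ values. By (1), $nf_s\ge rh-2r-1$, and hence
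$$3f_s\ge\lambda\,\bigl(r(r+2)-2\bigr).$$
By (8), this leaves only $r=2$ and $f_s=2$.

Write $T=\{e,e'\}$ and $W=\{s,a,b,e,e'\}$. In any coloring with these $s,T$ and with $g_s\ge3$,
$$\text{no two holes of }\mathcal C\text{ avoiding }s\text{ share a color of }T. \tag{9}$$
Indeed, if they shared $z\in T$, then Lemma 3.3 would apply on the three colors of $W\setminus\{s,z\}$, contradicting (3).

So the two holes avoiding $s$ are $abe$ and $abe'$, while $aee'$ and $bee'$ are not holes. Since $h\ge7$, at most one further triple is not a hole. By the symmetry between $e$ and $e'$, we may assume that $ase'$ and $bse'$ are both holes.

These two holes are $(s,e)$-ends. Since $x$ and $y$ are mates, one of the two has a mate different from $x$, $y$, and $sa$. Switch it. The coloring remains ready, so by the maximality of $f_s$, the mate was a hole of $\mathcal C$ avoiding $s$.

Thus $L$ is unchanged, and $\mathcal C$ still has two holes avoiding $s$. One of them is now $aee'$ or $bee'$, so the two share a color of $T$. This contradicts (9), and completes the proof of Lemma 2.4. ∎

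## References

[1] M. Aigner, E. Triesch, and Z. Tuza. Irregular assignments and vertex-distinguishing edge-colorings of graphs. In *Combinatorics '90*, Ann. Discrete Math. 52, pages 1–9. North-Holland, 1992.

[2] P. N. Balister, B. Bollobás, and R. H. Schelp. Vertex distinguishing colorings of graphs with $\Delta(G)=2$. *Discrete Math.*, 252:17–29, 2002.

[3] P. N. Balister, A. Kostochka, H. Li, and R. H. Schelp. Balanced edge colorings. *J. Combin. Theory Ser. B*, 90:3–20, 2004.

[4] C. Bazgan, A. Harkat-Benhamdine, H. Li, and M. Woźniak. On the vertex-distinguishing proper edge-colorings of graphs. *J. Combin. Theory Ser. B*, 75:288–301, 1999.

[5] D. Bryant and D. Horsley. Packing cycles in complete graphs. *J. Combin. Theory Ser. B*, 98:1014–1037, 2008.

[6] D. Bryant, D. Horsley, and B. Maenhaut. Decompositions into 2-regular subgraphs and equitable partial cycle decompositions. *J. Combin. Theory Ser. B*, 93:67–72, 2005.

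[7] A. C. Burris and R. H. Schelp. Vertex-distinguishing proper edge-colorings. *J. Graph Theory*, 26:73–82, 1997.

[8] A. G. Chetwynd and A. J. W. Hilton. Critical star multigraphs. *Graphs Combin.*, 2:209–221, 1986.

[9] S. Czerwiński. An asymptotic version of the Burris–Schelp conjecture for regular graphs of fixed degree. arXiv:2611.40105.

[10] Y. Gao, Z. Qin, and S. Shan. Vertex-distinguishing chromatic index of digraphs. arXiv:2608.01122.

[11] Y. Gao, S. Shan, and G. Wang. Vertex-distinguishing and sum-distinguishing edge coloring of regular graphs. arXiv:2412.05352.

[12] Y. Gao, S. Shan, G. Wang, and Y. Zhou. Vertex-distinguishing edge coloring of graphs. arXiv:2512.10827.

[13] W. He. Vertex-distinguishing edge and total colorings of graphs. arXiv:2612.14290.

[14] M. Stiebitz, D. Scheide, B. Toft, and L. M. Favrholdt. *Graph Edge Coloring: Vizing's Theorem and Goldberg's Conjecture*. Wiley, 2012.

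**Note on attribution.** Lemma 2.2 is not new. It is a special case of [13, Lemma 2.4], where the one-palette version is also credited to [10]. Its proof is included to keep the paper self-contained.
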